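# The sharp DiPerna–Lions threshold for autonomous vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We determine all pairs $(p,q)$ for which every time-independent divergence-free field $u\in W^{1,q}(\mathbb T^d)$ has unique $L^p$ solutions of the continuity equation and satisfies the chain rule for the divergence. The condition is $\frac1p+\frac1q\le1+\frac1{(d-1)p}$ with $(p,q)\ne(1,d-1)$. Almost-everywhere uniqueness of integral curves holds for all such fields if and only if $q>d-1$. These results disprove a conjecture of Buck and Modena. Our endpoint counterexample also proves a conjecture of Huysmans on time-dependent fields.

## 1. Introduction

For a divergence-free field $u\in W^{1,q}(\mathbb T^d;\mathbb R^d)$ and densities $\rho\in L^p$ with $\rho u\in L^1$, consider three questions.

* Does $\operatorname{div}(\rho u)=0$ imply $\operatorname{div}(\beta(\rho)u)=0$?
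* Are solutions of $\partial_t\rho+\operatorname{div}(\rho u)=0$ determined by their initial data?
* Is the integral curve through almost every point unique?

### Previous results

DiPerna and Lions [DL] answered the first two questions positively for $\frac1p+\frac1q\le1$. This settles $p=\infty$, so we assume $p<\infty$. Following work of Bruè, Colombo and De Lellis [BCD] on nonnegative solutions, Colombo and Sorella [CS] and Huysmans [H] recently extended the range to
$$\frac1p+\frac1q\le1+\frac1{dp},\qquad (p,q)\ne(1,d),$$
and to $p=1$, $\nabla u\in L^{d,1}$. This inequality is sharp for time-dependent fields, by Bruè, Colombo and Kumar [BCK]. Integral curves are almost everywhere unique when $q>d$ (Caravenna and Crippa [CC]) or $\nabla u\in L^{d,1}$ [BCD]. To my knowledge, these were also the best positive results for autonomous fields when $d\ge3$. For the plane, see [ABC, GK].

On the negative side, Buck and Modena [BM] showed that the chain rule fails for autonomous fields when $p>1$ and $\frac1p+\frac1q>1+\frac1{d-1}$. They conjectured that it fails, with arbitrarily prescribed defect, whenever $\frac1p+\frac1q>1+\frac1d$ [BM, Conjecture 1.2]. Giri and Sorella [GS] constructed autonomous fields with non-unique trajectories for $q<d-1$; see also Kumar [K].

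### New results

The sharp condition for autonomous fields is
$$\frac1p+\frac1q\le1+\frac1{(d-1)p},\qquad (p,q)\neq(1,d-1).\tag{A}$$

Fix an even mollifier $\eta$ supported in the unit ball and put $u_r=u*\eta_r$. We always use a Borel representative of $u$ that equals $\lim_k u_{2^{-k}}(x)$ wherever this limit exists. An *integral curve* is an absolutely continuous curve $\gamma$ with $\dot\gamma=u(\gamma)$ almost everywhere.

**Theorem 1.** *Let $d\ge3$ and $1\le p<\infty$. Assume either that $u\in W^{1,q}(\mathbb T^d;\mathbb R^d)$ and (A) holds, or that $p=1$, $u\in W^{1,1}$ and $\nabla u$ belongs to the Lorentz space $L^{d-1,1}$.*

*(a) Let $\rho\in L^p$, $\rho u\in L^1$ and $\operatorname{div}(\rho u)=f\in L^1$. Then*
$$\operatorname{div}(\beta(\rho)u)=\beta'(\rho)f+\big(\beta(\rho)-\rho\beta'(\rho)\big)\operatorname{div}u\tag{1}$$
*for every $\beta\in C^1(\mathbb R)$ such that $\beta(z)$ and $(1+|z|)\beta'(z)$ are bounded. No condition on $\operatorname{div}u$ is needed. If $\operatorname{div}u\in L^\infty$, it suffices that $\beta'$ be bounded.*

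*(b) Let $\operatorname{div}u\in L^\infty$ and let $X$ be the DiPerna–Lions flow. Suppose that $\rho\in L^1(0,T;L^p)$, with $\rho u\in L^1$, is a distributional solution of the continuity equation with datum $\rho_0\in L^1$. Then $\rho(t)=(X_t)_\#\rho_0$ for almost every $t$. In particular, such solutions are unique.*

*(c) If $p=1$ and $\operatorname{div}u\in L^\infty$, the integral curve through almost every point is unique. This covers every $q>d-1$.*

**Theorem 2.** *Let $d\ge3$ and $1\le p,q<\infty$, and suppose that (A) fails. There is a continuous divergence-free field $u\in W^{1,q}(\mathbb T^d;\mathbb R^d)$ with the following properties.*

*(a) For some $0\le\rho\in L^p$ and $\beta\in C_c^\infty(\mathbb R)$, we have $\operatorname{div}(\rho u)=0$ but $\operatorname{div}(\beta(\rho)u)\ne0$.*

*(b) The continuity equation has two nonnegative solutions in $C([0,1];L^p)$ with datum $1$.*

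*(c) At least two integral curves start from almost every point.*

*If the inequality in (A) fails, we may take $u\in C^\alpha$ for any given $\alpha<1$. If $(p,q)=(1,d-1)$, we may take $\nabla u\in L^{d-1,\sigma}$ for any given $\sigma>1$.*

For $1<p<d/(d-1)$, condition (A) allows $\frac1p+\frac1q>1+\frac1d$. An example is $d=3$, $p=4/3$, $q=8/5$. Thus the Buck–Modena conjecture is false in every dimension $d\ge3$. We do not study which defects can be prescribed when (A) fails.

Nelson conjectured that $u\cdot\nabla$ is essentially skew-adjoint for every divergence-free $u\in L^2$, and Aizenman [Ai] disproved this. We obtain the exact Sobolev threshold.

**Corollary 3.** *Let $d\ge3$. The operator $u\cdot\nabla$ with domain $C^\infty(\mathbb T^d)$ is essentially skew-adjoint on $L^2$ for all divergence-free $u\in W^{1,q}\cap L^2$ if and only if $q\ge2-2/d$.*

Our last result proves [H, Conjecture 1.4]. A version with boundedness in time in place of continuity is indicated in [CS, Remark 1.2].

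**Theorem 4.** *For every $n\ge2$ there is a continuous divergence-free field $b\in C([0,3];W^{1,n}(\mathbb T^n;\mathbb R^n))$ whose continuity equation has a nonzero solution $\rho\in C([0,3];L^1)$ with $\rho\ge-1$, supported in the time interval $[1,2]$.*

### Method and credit

The DiPerna–Lions commutator is a single-scale Calderón commutator. Lai [L], developing an idea of C. P. Calderón [C], estimates such commutators in the range $\frac1p+\frac1q>1$ as follows. He decomposes the gradient and discards an exceptional set off which the function is Lipschitz. He then controls the remainder cube by cube, using a Lorentz space at the endpoint.

We follow this scheme with an exceptional set made of *stream surfaces*. A bad cube of side $\ell$ meets a fraction $O(\ell/r)$ of the surfaces surrounding a trajectory at distance $r$. Since the cube does not move, it acts on them only for a time $O(\ell)$. This second factor gains one dimension. One cannot simply use a coordinate as time and apply the time-dependent theorem, because $u$ may be discontinuous and each component may change sign in every open set.

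Selection of surfaces by a stopping time, and Lemma 7 below, appear for time-dependent fields in [H, Lemmas 2.4–2.6]. We also use summation arguments of Hedberg [He] and Fuglede [F]. The counterexamples adapt the recursive, asynchronous motion of cubes in [K, BCK], arranged here so that the field is also Sobolev in time.

We use two standard results.

* **The flow** [DL]. If $u\in W^{1,1}(\mathbb T^d)$ has bounded divergence, it has an almost everywhere defined flow $X_t$, $t\in\mathbb R$, made of integral curves. The operators
$$U_tg=(g\circ X_t)\exp\int_0^t\operatorname{div}u(X_\tau)\,d\tau$$
form a strongly continuous group of isometries of $L^1$, and $U_{-t}g=(X_t)_\#g$. Divergence-free fields in $L^1_tW^{1,1}_x$ have measure-preserving flows.
* **Ambrosio's superposition principle** [AC]. Let $\rho_t\ge0$ be a weakly continuous solution of the continuity equation on a torus, for a Borel field $V$ with $\iint|V|\rho_t<\infty$. Then there is a finite positive measure on integral curves of $V$ whose time marginals are the $\rho_t$.

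From now on $n=d-1$. Functions on the torus are identified with periodic functions, and $M$ is the Hardy–Littlewood maximal operator.

## 2. A Calderón–Zygmund decomposition

Sections 2–5 assume the hypotheses of Theorem 1. By lowering $q$, or using $L^q\subset L^{n,1}$ for $q>n$, we reduce to two cases:

1. $p>1$, $1<q<n$ and $p'=q(n-1)/(n-q)$;
2. $p=1$ and $\nabla u\in L^{n,1}$.

In both cases $\mu:=M|\nabla u|$ belongs to $L^1(\mathbb T^d)$.

**Lemma 5.** *For each small dyadic $r$ there is a decomposition*
$$u=u_r+\sum_{Q\in\mathcal B_r}v_Q+w_r\quad\text{a.e.}\tag{2}$$
*Here $\mathcal B_r$ is a countable family of closed axis-parallel cubes in $\mathbb T^d$ with sides $\ell_Q\le r$. Each $v_Q$ is smooth and supported in $Q$. There are numbers $g_Q\ge |\nabla v_Q|+|v_Q|/\ell_Q$ such that, as $r\to0$,*
$$r^{d-2}\sum_{Q\in\mathcal B_r}g_Q\ell_Q^2\to0,\qquad \|w_r\|_{p'}=o(r).\tag{3}$$
*If $p=1$, then $\sup|w_r|=o(r)$, and (2) holds at every point where $\sum_{\mathcal B_r}|v_Q|<\infty$.*

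*Proof.* Let $\bar u$ be the mollification of $u$ at scale $r^{1/(d+2)}$. Since $\eta$ is even,
$$\|\bar u-\bar u*\eta_r\|_\infty\le Cr^2\|\nabla^2\bar u\|_\infty=o(r).$$
Put $\tilde u=u-\bar u$ and $g=|\nabla\tilde u|$. Then $g\to0$ in $L^q$ in case 1, and in $L^{n,1}$ in case 2.

For $j\ge0$, take the cubes $Q$ of side $\ell=2^{-j}r$ centred on $(\ell/2)\mathbb Z^d$. Choose a subordinate smooth partition of unity $\chi_Q$ with $|\nabla\chi_Q|\le C/\ell$, and set
$$v_Q=\chi_Q\,\big(\tilde u*\eta_{\ell/2}-\tilde u*\eta_\ell\big).$$
Let $a_Q$ be the mean of $g$ over $3Q$. By Poincaré's inequality we may take $g_Q=Ca_Q$.

Given thresholds $\lambda_j\ge0$, let $\mathcal B_r$ consist of the cubes with $a_Q>2\lambda_j$. For such a cube, $a_Q$ is at most twice the mean of $(g-\lambda_j)_+$ over $3Q$. Bounded overlap at each scale gives
$$r^{d-2}\sum_{Q\in\mathcal B_r}g_Q\ell_Q^2\le C\sum_j2^{j(n-1)}\int(g-\lambda_j)_+,\tag{4}$$
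$$\sum_{Q\notin\mathcal B_r}|v_Q|\le Cr\sum_j2^{-j}\min(\lambda_j,Mg).\tag{5}$$

In case 1, take $\lambda_j=2^{j(n-1)/(q-1)}$. The right side of (4) is at most
$$C\int g\sum_{\lambda_j<g}\lambda_j^{q-1}\le C\int g^q.$$
Splitting (5) where $\lambda_j$ crosses $Mg$ bounds it by $Cr(Mg)^{(n-q)/(n-1)}=Cr(Mg)^{q/p'}$. This has $L^{p'}$ norm at most $Cr\|g\|_q^{q/p'}=o(r)$.

In case 2, take $\lambda_j=g^*(2^{-jn})$, where $g^*$ is the decreasing rearrangement. Then $\int(g-\lambda_j)_+\le\int_0^{2^{-jn}}g^*$, and
$$\sum_j2^{j(n-1)}\int_0^{2^{-jn}}g^*+\sum_j2^{-j}\lambda_j\le C\int_0^\infty g^*(t)\,t^{1/n-1}dt=C\|g\|_{L^{n,1}}.$$
Hence (4) tends to zero and (5) is uniformly $o(r)$.

Set $w_r=\bar u-\bar u*\eta_r+\sum_{Q\notin\mathcal B_r}v_Q$ where the series converges absolutely, and $w_r=0$ elsewhere. At any point where the full series $\sum|v_Q|$ converges, telescoping shows that $u_{2^{-k}}$ converges to the right side of (2). This happens almost everywhere, since $\sum|v_Q|\le CrMg$. It also proves the last assertion. ∎

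## 3. Regular curves

Fix $\rho$ and $f$ as in Theorem 1(a), and a Borel representative of $\Phi=(u,\nabla u,\rho,\rho u,f)$. Let $\nu_r$ be the sum of the uniform probability measures on the ball $B_{3r}$ and on the $d$ coordinate discs $B_r\cap\{z_i=0\}$. Extend $\mathcal B_r$ periodically and define
$$\begin{aligned}e_r(x)={}&\frac1{r^2}\sum_{\substack{Q\in\mathcal B_r\\ \operatorname{dist}(x,Q)\le3r}}g_Q\ell_Q^2+\frac{|u_r(x)-u(x)|}{r}\\&+\int\Big(|\Phi(x+z)-\Phi(x)|+\frac{\big((1+|\rho|)|w_r|\big)(x+z)}r\Big)\,d\nu_r(z).\end{aligned}$$
Then $\|e_r\|_{L^1(\mathbb T^d)}\to0$. This follows from (3), Hölder's inequality, continuity of translations in $L^1$, and $\|u_r-u\|_1=o(r)$, which holds because $\eta$ is even.

From now on $r$ tends to zero along a sequence for which $\sum_r\|e_r\|_1<\infty$. Put
$$H=|\Phi|+\mu+\sum_re_r\in L^1(\mathbb T^d).$$
Redefine $H=+\infty$ on a Borel null set containing the non-Lebesgue points of $u$ and the set $\{u=0,\ \nabla u\ne0\}$.

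Call an integral curve $\gamma:I\to\mathbb R^d$, defined on a nondegenerate compact interval, **regular** if $\int_IH(\gamma)\,dt<\infty$. For such a curve, $\int_Ie_r(\gamma)\,dt\to0$.

**Lemma 6.** *A regular curve is $C^1$, satisfies $\dot\gamma=u(\gamma)$ everywhere, and has $u_r(\gamma)\to u(\gamma)$ uniformly. Either it is constant or its velocity never vanishes.*

*Proof.* The standard inequality $|u(x)-u(x')|\le C|x-x'|(\mu(x)+\mu(x'))$ holds at Lebesgue points. Partition $I$ into equal intervals $I_i$, and let $a_i$ be the mean of $|\dot\gamma|$ on $I_i$. Averaging the inequality along $\gamma$ over $I_i\times I_{i+1}$ gives
$$|a_{i+1}-a_i|\le C(a_i+a_{i+1})\int_{I_i\cup I_{i+1}}\mu(\gamma).$$
For fine partitions this implies $\max a_i\le\exp\big(C\int_I\mu(\gamma)\big)\min a_i$. Letting the mesh tend to zero, we find that $|\dot\gamma|$ is almost everywhere comparable to its mean over $I$.

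In particular, $|\frac d{dt}u_{2^{-k}}(\gamma)|\le C\|\dot\gamma\|_\infty\,\mu(\gamma)$. The functions $u_{2^{-k}}(\gamma)$ are therefore equicontinuous. They converge almost everywhere, hence uniformly. By our choice of representative, their limit is $u(\gamma)$ at every time. The assertions follow. ∎

## 4. Almost invariant cutoffs

**Lemma 7.** *Let $K$ be compact and convex, and let $A\subset\mathbb R$ be Borel. Suppose that $\Theta$ is Lipschitz on $K$, and differentiable with $|\nabla\Theta|\le L$ at every point of $K\cap\Theta^{-1}(A)$. Then $|A\cap\Theta(K)|\le L\operatorname{diam}K$.*

*Proof.* Let $\theta$ be the restriction of $\Theta$ to a segment from a minimum point to a maximum point, parametrized by length. Then $|A\cap\Theta(K)|=\int\mathbf 1_A(\theta)\theta'\le L\operatorname{diam}K$. ∎

Write $x=(y,s)\in\mathbb R^n\times\mathbb R$. Let $\gamma$ be a regular curve with $\dot\gamma_d>0$. Its image is a $C^1$ graph $P(s)=(\Gamma(s),s)$ over an interval $J=[s_0,s_1]$. Put
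$$T_r=\{(y,s):s\in J,\ |y-\Gamma(s)|<r\}.$$

**Proposition 8.** *There are $\kappa,C>0$ and, for all small $r$, Lipschitz functions $\phi_r:\mathbb R^n\times J\to[0,1]$ with $\phi_r=1$ on $T_{\kappa r}$, $\phi_r=0$ outside $T_r$, and*
$$|u\cdot\nabla\phi_r|\le C\big(r+|w_r|/r\big)\quad\text{a.e.}\tag{6}$$
*If $p=1$, then $\|(\phi_r\circ\tilde\gamma)'\|_\infty=o(1)$, uniformly over all integral curves $\tilde\gamma$ in $\mathbb R^n\times J$.*

*Proof.* Constants may depend on $\gamma$, but not on $r$. Since $ds$ and $dt$ are comparable, $\mu(P)\in L^1(J)$ and $\int_Je_r(P)\to0$.

Choose $\delta>0$ and $F\in C_c^\infty(\mathbb R^d;\mathbb R^n)$ such that
$$\xi=\xi_d\,(F(\xi),1)\quad\text{whenever }\operatorname{dist}(\xi,\dot\gamma(I))\le\delta.\tag{7}$$
Then $\Gamma'=F(u(P))$.

Let $\mathcal Q$ consist of the cubes of $\mathcal B_r$ that meet $T_r$. Each is within distance $3r$ of $P(s)$ for a set of $s\in J$ of measure at least $r/C$. Hence
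$$\varepsilon_r:=\frac1r\sum_{\mathcal Q}g_Q\ell_Q^2\le C\int_Je_r(P)\to0.$$
Choose a finite family $\mathcal F\subset\mathcal Q$ with $r^{-1}\sum_{\mathcal Q\setminus\mathcal F}g_Q\ell_Q^2\le r^3$. Put $v=\sum_{\mathcal F}v_Q$ and $b=u_r+v$.

Let $Y_s$ be the smooth flow of $dy/ds=F(b(y,s))$ with $Y_{s_0}=\mathrm{id}$. Define
$$\Theta(y,s)=r^{-1}|Y_s^{-1}(y)-\Gamma(s_0)|.$$
This function is locally Lipschitz. Where it is positive, it is smooth and
$$\partial_s\Theta+F(b)\cdot\nabla_y\Theta=0.\tag{8}$$
For $c>0$, let $S_c=\{\Theta=c\}$, and let $S_c(s)$ be its slice at height $s$. Set
$$G_c(s)=\sum_{Q\in\mathcal F:\ Q\cap S_c(s)\ne\emptyset}g_Q.$$
This is a bounded Borel function of $(c,s)$. On $S_c(s)$ we have $|\nabla v|+|v|/r\le G_c(s)$.

**Step 1: control of a surface until a stopping time.** Follow a trajectory $y(s)$ of $Y$ on $S_c$, and put $R(s)=|y(s)-\Gamma(s)|/r$, so that $R(s_0)=c$. On $B(P(s),r)$ we have $|\nabla u_r|\le C\mu(P(s))$. Thus, as long as $R\le1$,
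$$|R'|\le C_1\big(\mu(P)R+G_c+e_r(P)\big).$$
Define
$$\Lambda=\exp\Big(C_1\int_J\mu(P)\Big),\qquad a=\frac1{6\Lambda},\qquad\kappa=\frac a{2\Lambda},\qquad\vartheta=\frac\kappa{2C_1},$$
$$A(s)=\Big\{c\in[a,2a]:\int_{s_0}^sG_c\le\vartheta\Big\}.$$
Take $r$ so small that $\int_Je_r(P)\le\vartheta$. For $c\in A(s)$, Gronwall's inequality and continuity give, up to height $s$,
$$\kappa\le c/\Lambda-\kappa\le R\le\Lambda(c+\kappa)\le\tfrac12.\tag{9}$$
Along this part of the trajectory, $|\nabla_y(F\circ b)|\le C(\mu(P)+G_c)$. The variational equation therefore gives $|(\nabla Y_s)^{-1}|\le C$ at its starting point. Using (8) and the boundedness of $F$, we obtain
$$|\nabla_{y,s}\Theta|\le C/r\quad\text{on }S_c(s),\quad c\in A(s).\tag{10}$$

**Step 2: most surfaces are never stopped.** Fix $s$, and apply Lemma 7 and (10) to the slice of $Q$ at height $s$. This gives
$$|\{c\in A(s):S_c(s)\cap Q\ne\emptyset\}|\le C\ell_Q/r.$$
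The slice is nonempty only for $s$ in an interval of length $\ell_Q$. For every $c\in[a,2a]\setminus A(s_1)$ we have $\int_J\mathbf 1_{A(s)}(c)G_c(s)\,ds=\vartheta$. Consequently
$$\vartheta\,\big|[a,2a]\setminus A(s_1)\big|\le\int_J\int_{A(s)}G_c(s)\,dc\,ds\le\frac Cr\sum_{\mathcal F}g_Q\ell_Q^2\le C\varepsilon_r.$$

**Step 3: most surfaces are stream surfaces of $b$.** Apply Lemma 7 again, now to $Q\cap(\mathbb R^n\times J)$ and $A(s_1)$. For every $\mathcal E\subset\mathcal Q$ it gives
$$\int_{A(s_1)}\ \sum_{Q\in\mathcal E:\ Q\cap S_c\ne\emptyset}g_Q\ell_Q\ dc\le\frac Cr\sum_{\mathcal E}g_Q\ell_Q^2.$$
Use Chebyshev's inequality with $\mathcal E=\mathcal F$ and with $\mathcal E=\mathcal Q\setminus\mathcal F$. For small $r$ we find a Borel set $A\subset A(s_1)$ with $|A|\ge a/2$ such that
$$|v|\le\delta/2,\qquad\sum_{\mathcal Q\setminus\mathcal F}|v_Q|\le r^2\qquad\text{on }\Theta^{-1}(A).\tag{11}$$
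By (9), $\Theta^{-1}(A)\subset T_r$. So (2) gives $|u-b|\le r^2+|w_r|$ almost everywhere on $\Theta^{-1}(A)$, and everywhere on this set if $p=1$.

For $s'\in J$ with $|s'-s|\le r$, we have $\sup_{B(P(s),r)}|\nabla u_r|\le C\mu(P(s'))$. Averaging in $s'$ shows that, for $(y,s)\in T_r$,
$$|u_r(y,s)-u_r(P(s))|\le C\int_{J\cap[s-r,s+r]}\mu(P).$$
The right side tends to zero uniformly in $s$. By Lemma 6 and (11), $|b(y,s)-u(P(s))|\le\delta$ on $\Theta^{-1}(A)$ for small $r$. Now (7) and (8) give $b\cdot\nabla\Theta=0$ there. With (10) we conclude that
$$|u\cdot\nabla\Theta|\le C(r+|w_r|/r)\tag{12}$$
almost everywhere on $\Theta^{-1}(A)$, and everywhere on it if $p=1$.

**Step 4: the cutoff.** Set
$$\phi_r(x)=|A\cap(\Theta(x),\infty)|\,/\,|A|.\tag{13}$$
For $c\in A$, the surface $S_c$ misses the connected sets $T_{\kappa r}$ and $(\mathbb R^n\times J)\setminus T_r$, by (9). Inspection at $s=s_0$ shows that $\Theta<c$ on the first set and $\Theta>c$ on the second. Thus $\phi_r$ has the required values.

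Since $\nabla\phi_r=-|A|^{-1}\mathbf 1_A(\Theta)\nabla\Theta$ almost everywhere, (12) gives (6). Along an integral curve $\tilde\gamma$, the one-dimensional chain rule gives
$$(\phi_r\circ\tilde\gamma)'=-|A|^{-1}\big(\mathbf 1_A(\Theta)\,u\cdot\nabla\Theta\big)(\tilde\gamma)\quad\text{a.e.}$$
If $p=1$, this is uniformly $o(1)$, because (12) holds everywhere on $\Theta^{-1}(A)$. ∎

At a stagnation point, ordinary spheres suffice.

**Lemma 9.** *Suppose that $H(x)<\infty$ and $u(x)=0$. There are Lipschitz functions $0\le\phi_r\le1$, equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,2r)$, with*
$$|u\cdot\nabla\phi_r|\le C\big(e_r(x)+|w_r|/r\big)\quad\text{a.e.}$$
*If $p=1$, then $\|(\phi_r\circ\tilde\gamma)'\|_\infty=o(1)$ for every integral curve $\tilde\gamma$.*

*Proof.* We have $\nabla u(x)=0$ and $e_r(x)\to0$. The definition of $e_r$ gives $|u_r(x)|\le re_r(x)$, and $|\nabla u_r|\le Ce_r(x)$ on $B(x,2r)$. Hence $|u_r|\le Cre_r(x)$ on that ball.

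Let $\Theta=|\cdot-x|/r$. Then
$$\int_1^2\sum_{Q\in\mathcal B_r:\ Q\cap\{\Theta=c\}\ne\emptyset}g_Q\ell_Q\ dc\le Cre_r(x).$$
So there is a Borel set $A\subset(1,2)$ with $|A|\ge1/2$ and $\sum_{\mathcal B_r}|v_Q|\le Cre_r(x)$ on $\Theta^{-1}(A)$. Define $\phi_r$ by (13), use (2), and conclude as in Step 4. ∎

## 5. Proof of Theorem 1

**Proposition 10.** *Let $\gamma:I\to\mathbb R^d$ be regular.*

*(i) The function $\rho\circ\gamma$ belongs to $W^{1,1}(I)$, with derivative $(f-\rho\operatorname{div}u)\circ\gamma$.*

*(ii) Let $p=1$. If an integral curve $\tilde\gamma$, defined on a subinterval of the interior of $I$, agrees with $\gamma$ at one time, then it agrees with $\gamma$ throughout that subinterval.*

*Proof.* Suppose first that $\gamma\equiv x$. Lemma 9 gives
$$\int f\phi_r=-\int\rho u\cdot\nabla\phi_r=o(r^d).$$
Also $\int|f-f(x)|\phi_r=o(r^d)$, so $f(x)=0$. Since $\operatorname{div}u(x)=0$, (i) follows. In (ii), $\phi_r(\tilde\gamma(t))\ge1-o(1)$, which forces $\tilde\gamma(t)=x$.

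Otherwise $\dot\gamma$ never vanishes. Both statements are local; for (ii), note that the set of times of agreement is closed. After shortening the arc, and permuting or reflecting coordinates, we may assume $\dot\gamma_d>0$ and use Proposition 8.

(i) The functions $k_r(s)=r^{-n}\int\phi_r(y,s)\,dy$ are bounded above and below by positive constants. Pass to a subsequence with a weak-* limit $k\in L^\infty(J)$.

Test $\operatorname{div}(\rho u)=f$ against $r^{-n}\zeta(s)\phi_r$, where $\zeta\in C_c^\infty(s_0,s_1)$. Lipschitz test functions are allowed because $\rho u$ and $f$ are locally integrable. By (6),
$$r^{-n}\int|\rho u\cdot\nabla\phi_r|\le C\int_J\big(r|\rho(P)|+e_r(P)\big)\to0.$$
In the two remaining terms, replacing $\rho u_d$ and $f$ by their values at $P(s)$ costs at most $C\int_Je_r(P)$. The same argument applies with $(1,\operatorname{div}u)$ in place of $(\rho,f)$. Evaluating all functions along $P$, we obtain the distributional identities
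$$(\rho u_dk)'=fk,\qquad(u_dk)'=k\operatorname{div}u.$$
Since $u_dk$ is bounded below by a positive constant, the quotient rule gives $\rho\circ P\in W^{1,1}(J)$ and $u_d\,(\rho\circ P)'=f-\rho\operatorname{div}u$. Changing back to $t$ proves (i).

(ii) For $t$ near a time of agreement, $\tilde\gamma(t)$ stays in the slab $\mathbb R^n\times J$. There $\phi_r(\tilde\gamma(t))\ge1-o(1)$, so $\tilde\gamma(t)\in T_r$ for all small $r$. Thus $\tilde\gamma=P(\tilde\gamma_d)$. Both $\gamma_d$ and $\tilde\gamma_d$ solve $\dot s=u_d(P(s))$. The right side is continuous and positive by Lemma 6, so the two solutions coincide. ∎

**Proof of (a).** Let $\chi(\xi)=\operatorname{dist}(\xi,\mathbb Z)$. The field
$$V(x,\xi)=\big(\chi'(\xi)u(x),\,-\chi(\xi)\operatorname{div}u(x)\big)$$
is integrable and divergence-free on $\mathbb T^{d+1}$. By superposition, there is a probability measure $\pi$ on its integral curves $(\gamma,\xi):[0,1]\to\mathbb T^{d+1}$ whose time marginals are all Lebesgue measure.

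For $\pi$-almost every curve, $\int_0^1H(\gamma)<\infty$. Hence $\gamma$ is a regular curve of $u$ on every compact interval where $0<\xi<1/2$.

Take $\varphi\in C^\infty(\mathbb T^d)$ and $\zeta\in C_c^\infty(0,1/2)$ with $\int\zeta=1$. Put $h=\beta'(\rho)(f-\rho\operatorname{div}u)\in L^1$. By Proposition 10, the function $Z=\beta(\rho)\varphi\,\zeta(\xi)$ is $W^{1,1}$ along almost every curve. Its derivative is the restriction to the curve of
$$Z_1=\big(h\varphi+\beta(\rho)u\cdot\nabla\varphi\big)\zeta(\xi)-\beta(\rho)\varphi\,\xi\zeta'(\xi)\operatorname{div}u\in L^1(\mathbb T^{d+1}).$$
The $\pi$-average of $Z$ does not depend on time, so $\int Z_1=0$. Since $\int\xi\zeta'=-1$, this is (1) tested against $\varphi$.

If $\operatorname{div}u$ and $\beta'$ are bounded, multiply $\beta'$ by cutoffs and pass to the limit in (1) by dominated convergence.

**Proof of (b).** When $\operatorname{div}u$ is bounded, Fubini's theorem shows that almost every flow line is regular on every compact interval. Proposition 10(i) therefore gives $\frac d{dt}U_t\rho=U_tf$ in $L^1$, for every pair $(\rho,f)$ as in (a).

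Now let $\rho$ be a time-dependent solution, and let $\rho^\epsilon$ be its mollification in time. Because $u$ is autonomous, for $\epsilon<t<T-\epsilon$ we have
$$\rho^\epsilon(t)\in L^p,\qquad\rho^\epsilon(t)u\in L^1,\qquad\operatorname{div}(\rho^\epsilon(t)u)=-\partial_t\rho^\epsilon(t)\in L^1.$$
Hence $\frac d{dt}\big(U_t\rho^\epsilon(t)\big)=0$. Letting $\epsilon\to0$ gives $\rho(t)=U_{-t}g$ for some $g\in L^1$ and almost every $t$. The initial condition forces $g=\rho_0$.

**Proof of (c).** Take $\rho=f=0$ in the definition of $H$, and apply Proposition 10(ii) to the flow lines. ∎

## 6. Counterexamples

Let $n\ge2$. We construct a continuous field $b(y,s)$ and a density $\rho\ge0$ on $\mathbb T^n\times[0,1]$ such that
$$\operatorname{div}_yb=0,\qquad\partial_s\rho+\operatorname{div}_y(\rho b)=0,\qquad\rho(0)=1,\qquad\rho(1)=2^n\mathbf 1_{Q(0,1/2)}.\tag{14}$$
Here $Q(z,L)=z+(-L/2,L/2)^n$, and $Q(0,1)$ serves as a fundamental domain.

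### 6.1. The construction

Choose $\Psi\in C_c^\infty(Q(0,1);\mathbb R^{n\times n})$ with divergence-free columns and $\Psi=\mathrm{Id}$ on $Q(0,1/2)$. For column $i$ one can take $\partial_j(\psi y_j)e_i-\partial_i(\psi y_j)e_j$, where $j\ne i$ and $\psi$ is a cutoff. Set
$$\Psi_m(y)=\frac1m\sum_{i=0}^{m-1}\Psi(2^iy),\qquad\Xi_m=|\Psi_m|+|\nabla\Psi_m|.$$
The matrices $\Psi_m$ are uniformly bounded, and $\Psi_m=\mathrm{Id}$ on $Q(0,2^{-m})$.

The parameters are a number $\tau\in(0,1/5]$, an even integer $N>1/\tau$, and integers $m_k\ge1$. Put
$$\ell_0=\tfrac12,\qquad\ell_{k+1}=2^{-m_k}\ell_k/N,\qquad\theta_k=N^k\ell_k.$$
Let $\mathcal G$ be the set of centres of the $N^n$ equal subcubes of $Q(0,1)$. Split it into two halves $\mathcal G_1,\mathcal G_2$. For a finite set $Z$, write
$$\varrho_k(Z,L)=N^{-kn}L^{-n}\sum_{z\in Z}\mathbf 1_{Q(z,L)}.$$
Then $\varrho_k(Z,L)=\varrho_{k+1}(Z+L\mathcal G,L/N)$ almost everywhere.

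A *task of level $k$* occupies a time interval of length $\tau^k$. Its data are a set $Z$ of $(N^n/2)^k$ points and a number $L\in[\ell_k,N^{-k}]$, such that the cubes $Q(z,L)$ are disjoint. During the task, outside these cubes, $b$ vanishes and $\rho$ does not change. Inside them, a *forward* task changes the density from $\varrho_k(Z,L)$ to $\varrho_k(Z,\ell_k)$. A *backward* task is the time reversal of a forward task.

A forward task consists of three consecutive stages.

1. Perform, one after the other, the forward tasks of level $k+1$ with data $(Z+L\mathcal G_i,\,L/N)$, $i=1,2$.
2. Perform a *motion* of duration $(1-4\tau)\tau^k$. Let $\lambda(s)$ decrease smoothly from $L$ to $\ell_k$ and be constant near the endpoints, with $|\lambda^{(j)}|\le CN^{-k}\tau^{-jk}$ for $j=1,2$. Inside the cubes of the task, put
$$\rho=\varrho_{k+1}(Z+\lambda\mathcal G,\ell_{k+1}),\qquad b=\lambda'\sum_{z\in Z,\ \xi\in\mathcal G}\Psi_{m_k}\Big(\frac{y-z-\lambda\xi}{\ell_k/N}\Big)\xi.$$
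3. Perform, one after the other, the backward tasks of level $k+1$ with data $(Z+\ell_k\mathcal G_i,\,\ell_k/N)$, $i=1,2$.

The densities match at the junctions. During a motion, the summands of $b$ have disjoint supports inside the cubes of the task. The field equals $\lambda'\xi$ on the moving cube $Q(z+\lambda\xi,\ell_{k+1})$. Thus both equations in (14) hold during each motion.

Start with the forward task of level $0$ with data $(\{0\},1)$, and iterate. There are $4^k$ tasks of level $k$, of total duration $(4\tau)^k\to0$. Hence the motions fill almost all of $[0,1]$.

Let $b_k$ be the smooth field formed by all motions of level $k$. Since $|b_k|\le C(N\tau)^{-k}$, the field $b=\sum_kb_k$ is continuous and divergence-free.

Within a task of level $k$, each of its cubes always carries mass $N^{-kn}$, and their total mass is $2^{-k}$. For two times $s,s'$ of that task at which $\rho$ has been defined, and for smooth $\varphi$, it follows that
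$$\|\rho(s)-\rho(s')\|_1\le2^{1-k},\qquad\Big|\int\varphi\,(\rho(s)-\rho(s'))\Big|\le C_\varphi(2N)^{-k}.\tag{15}$$
The interval $[0,1]$ is the union of the level-$k$ tasks and finitely many motions, and $\rho$ is $L^1$-continuous on each motion. So the first bound shows that $\rho$ extends to an element of $C([0,1];L^1)$.

The function
$$E(s)=\int\varphi\rho(s)-\int_0^s\!\!\int\rho\, b\cdot\nabla\varphi$$
is constant on each motion. By (15), its oscillation on $[0,1]$ is at most $C_\varphi4^k\big((2N)^{-k}+\tau^k\big)$, which tends to zero. This proves (14).

### 6.2. The parameters

Differentiating $b_k$ and using $N\tau>1$ gives, during a motion of level $k$,
$$|b_k|+|\nabla_{y,s}b_k|\le\frac{CN}{\tau^k\theta_k}\sum_{z,\xi}\Xi_{m_k}\Big(\frac{y-z-\lambda\xi}{\ell_k/N}\Big).\tag{16}$$
At each time, the distribution function of the last sum is at most $\theta_k^n$ times that of $\Xi_{m_k}$. During such a motion we also have $\rho\le\theta_{k+1}^{-n}$ and $\int\rho=1$.

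**The strict case.** Failure of the inequality in (A) is equivalent to $n(p-1)(q-1)<n-q$. Choose $a$ with
$$a>n(p-1),\qquad a(q-1)<n-q.$$
Take $m_k=m$, $\epsilon=2^{-m}$ and $\tau=\epsilon^a$. Then $\theta_k=\epsilon^k/2$. With constants independent of $k$,
$$\iint|\nabla_{y,s}b_k|^q\le C\big(4\epsilon^{\,n-q-a(q-1)}\big)^k,\qquad\iint\rho^p\le C\sum_k\big(4\epsilon^{\,a-n(p-1)}\big)^k.$$
For large $m$, both ratios are less than one and $\tau\le1/5$. Hence $b\in W^{1,q}$ and $\rho\in L^p$, jointly in $(y,s)$.

These ratios do not involve $N$. Interpolating the bounds for $b_k$ and its gradient gives
$$\|b_k\|_{C^\alpha}\le C(N\tau)^{-k(1-\alpha)}(\tau\epsilon)^{-k\alpha}.$$
This is summable for large $N$, so $b\in C^\alpha$.

**The endpoint $(p,q)=(1,n)$.** Take $\tau=1/5$ and $N=6$. We may assume $1<\sigma\le n$. On $Q(0,1)$ we have $\Xi_m(y)\le Cm^{-1}\min(|y|^{-1},2^m)$. Hence
$$\|\Xi_m\|_{L^{n,\sigma}}\le Cm^{1/\sigma-1}\to0.$$
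The prefactor in (16) depends only on $k$ and $m_0,\dots,m_{k-1}$. We can therefore choose the $m_k$ successively so that $|b_k|+|\nabla_{y,s}b_k|$ has $L^{n,\sigma}$ norm at most $2^{-k}$, both on each time slice and on $\mathbb T^n\times(0,1)$. It follows that
$$\nabla_{y,s}b\in L^{n,\sigma}\subset L^n,\qquad b\in C([0,1];W^{1,n}(\mathbb T^n)).$$

### 6.3. Conclusions

Concatenate five pieces of equal duration: rest, the construction above, rest, its time reversal, and rest. Rescale the total duration to one, multiplying the field by $5$. We keep the names $b$ and $\rho$. They are now periodic in $s$, with
$$\rho=1\ \text{ for }|s|\le\tfrac15,\qquad\rho=2^n\mathbf 1_{Q(0,1/2)}\ \text{ for }\tfrac25\le s\le\tfrac35.$$

**Proof of Theorem 4.** Use the endpoint parameters. Place one period of $(b,\rho-1)$ in the time interval $[1,2]$, and extend by zero. ∎

**Proof of Theorem 2.** Put $u=(b,1)$ on $\mathbb T^{n+1}=\mathbb T^d$. This field has the stated regularity, and $\operatorname{div}u=\operatorname{div}(\rho u)=0$.

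(a) Choose $\beta$ with $\beta(1)=1$ and $\beta(0)=\beta(2^n)=0$. Then $\int\beta(\rho)\,dy$ is not constant in $s$, so $\operatorname{div}(\beta(\rho)u)\ne0$.

(b) Take a nonzero $\omega\in C^\infty(\mathbb T;[0,1])$ supported in $[-\frac1{10},\frac1{10}]$. Both the constant $1$ and
$$1+\omega(s-t)\big(\rho(y,s)-1\big)$$
are nonnegative solutions in $C([0,1];L^p)$ with datum $1$. They differ at $t=1/2$.

(c) Return to the field in (14). Let $D$ be the set of initial points for which $dy/ds=b(y,s)$ has only one solution on $[0,1]$. By Peano's theorem, solutions from these points are also unique on shorter intervals.

Let $K=Q(z,N^{-k})$ be a cube of the $k$-th $N$-adic subdivision of $Q(0,1)$. Descending through stage 1 only, we find a forward task of level $k$ that has $K$ among its cubes. Before this task, $b=0$ and $\rho=1$ on $K$. Until the task ends, $\rho\mathbf 1_K$ solves the continuity equation, by the argument following (15).

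By superposition, almost every point of $K$ starts a trajectory that lies in $Q(z,\ell_k)$ when the task ends. For almost every point of $D\cap K$, this trajectory is that of the measure-preserving DiPerna–Lions flow. Hence $D\cap K$ has outer measure at most $\ell_k^n$. Summing over $K$ gives $|D|\le\theta_k^n\to0$.

Finally, the flow of $u$ carries each slice $\mathbb T^n\times\{s\}$ to the slice where the construction starts, preserving $n$-dimensional measure. Thus almost every point of $\mathbb T^d$ starts at least two integral curves. ∎

**Proof of Corollary 3.** Essential skew-adjointness means that neither equation $\operatorname{div}(gu)=\pm g$ has a nonzero real solution $g\in L^2$. For $p=2$, condition (A) reads $q\ge2-2/d$.

If this holds, integrate (1) with $\beta(z)=z^2/(1+z^2)$. We get $\int g\beta'(g)=0$, and so $g=0$.

If it fails, use the example above with $p=2$. The function $g=e^s(\rho-1)$ vanishes near $s=0$ and $s=1$, so it defines a nonzero element of $L^2(\mathbb T^d)$. It satisfies $\operatorname{div}(gu)=g$. ∎

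## References

[Ai] M. Aizenman, *On vector fields as generators of flows: a counterexample to Nelson's conjecture*, Ann. of Math. 107 (1978).

[ABC] G. Alberti, S. Bianchini, G. Crippa, *A uniqueness result for the continuity equation in two dimensions*, J. Eur. Math. Soc. 16 (2014).

[AC] L. Ambrosio, G. Crippa, *Continuity equations and ODE flows with non-smooth velocity*, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).

[BCD] E. Bruè, M. Colombo, C. De Lellis, *Positive solutions of transport equations and classical nonuniqueness of characteristic curves*, Arch. Ration. Mech. Anal. 240 (2021).

[BCK] E. Bruè, M. Colombo, A. Kumar, *Sharp nonuniqueness in the transport equation with Sobolev velocity field*, J. Eur. Math. Soc.; arXiv:2405.01670.

[BM] M. Buck, S. Modena, *On the failure of the chain rule for the divergence of Sobolev vector fields*, arXiv:2204.01363.

[C] C. P. Calderón, *On commutators of singular integrals*, Studia Math. 53 (1975).

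[CC] L. Caravenna, G. Crippa, *A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation*, arXiv:1812.06817.

[CS] R. Colombo, M. Sorella, *On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields*, arXiv:2612.02149.

[DL] R. J. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).

[F] B. Fuglede, *Extremal length and functional completion*, Acta Math. 98 (1957).

[GK] N. A. Gusev, M. V. Korobkov, *The Nelson conjecture and chain rule property*, arXiv:2411.09338.

[GS] V. Giri, M. Sorella, *Non-uniqueness of integral curves for autonomous Hamiltonian vector fields*, arXiv:2108.05050.

[H] L. Huysmans, *The sharp well-posedness threshold for transport and applications to fluid equations*, arXiv:2612.05928.

[He] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).

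[K] A. Kumar, *Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields*, arXiv:2301.05185.

[L] X. Lai, *Multilinear estimates for Calderón commutators*, arXiv preprint, December 2017.
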